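\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}

\def\calA{\mathcal{A}}
\def\calC{\mathcal{C}}
\def\calR{\mathcal{R}}
\def\AAA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\NP}{\mathrm{NP}}

\begin{document}

\title{Newton Slopes for Kummer Towers}
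\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We twist an exponential sum on a variety over $\FF_q$ by the multiplicative characters of $\FF_{q^n}$. We prove that, as $n$ grows, the Newton slopes of almost all the resulting L-functions concentrate at finitely many real numbers. Up to integer shifts, these numbers are Lyapunov exponents of a random product of Dwork operators. The characteristic is arbitrary, no smoothness, nondegeneracy or genericity is assumed, and the characters may be restricted to those of order dividing $d$, for any divisor $d\geq q^{\delta n}$ of $q^n-1$. It follows that the slopes in the Kummer tower of any curve have an atomic limit law along these degrees. For the abelian covers of the line with four branch points, we show that the limit lies strictly above the Hodge bound, wherever the branch points are placed.
\end{abstract}

\maketitle

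\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $q$ is a power of a prime $p$, and $v$ is the valuation of $\overline{\QQ}_p$ with $v(q)=1$. Characters take their values in $\overline{\QQ}_p^\times$, and $\psi$ is a nontrivial character of $\FF_p$. Let $X$ be a separated scheme of finite type over $\FF_q$, let $f$ be a regular function on $X$, and let $h=(h_1,\dots,h_m):X\to\GG_m^m$ be a morphism. To a character $\chi$ of $(\FF_{q^n}^\times)^m$ we attach the sums
\[
S(k,\chi)=\sum_{x\in X(\FF_{q^{nk}})}\chi\big(\Nm_{\FF_{q^{nk}}/\FF_{q^n}}h(x)\big)\,\psi\big(\Tr_{\FF_{q^{nk}}/\FF_p}f(x)\big)
\]
and the rational function
\[
L(\chi,s)=\exp\Big(\sum_{k\geq1}S(k,\chi)\frac{s^k}{k}\Big)=\frac{\prod_i(1-\alpha_is)}{\prod_j(1-\beta_js)}.
\]
When $f=0$, these are the L-functions of the \emph{Kummer tower}
\[
X_d:\quad y_1^d=h_1(x),\ \dots,\ y_m^d=h_m(x)\qquad(p\nmid d).
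\]
Indeed, if $d$ divides $q^n-1$, then
\[
Z(X_d\otimes\FF_{q^n},s)=\prod_{\chi^d=1}L(\chi,s).
\]

The archimedean distribution of the $\alpha_i$ and $\beta_j$, as $\chi$ varies and $n\to\infty$, is the subject of the equidistribution theorems of Katz \cite{Ka} and of Forey, Fres\'an and Kowalski \cite{FFK}. This paper is about the corresponding $p$-adic problem: how are their valuations distributed?

For Gauss and Jacobi sums, Stickelberger's theorem turns this into a question about digit sums. In this way Griffon \cite{Gr} and Ulmer \cite{Ul} showed that most slopes concentrate at the center of symmetry for Fermat surfaces and related varieties. For general sums there is no such formula. Adolphson and Sperber \cite{AS} gave a lower bound for the Newton polygon of a nondegenerate twisted sum. Exact results, such as those of Bouw \cite{Bo} and of Blache, F\'erard and Zhu \cite{BFZ}, concern a fixed character and generic coefficients. For a fixed curve, the closest result we know is Tamagawa's limit formula \cite{Ta} for the average $p$-rank of abelian covers of exponent $p^n-1$, which counts the slopes that are exactly zero. We shall prove a limit law for all the slopes, for every triple $(X,f,h)$.

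\begin{notation}
The \emph{slope} of a reciprocal zero or pole $\alpha$ of $L(\chi,s)$ is $v(\alpha)/n$. We record the slopes in the signed measure
\[
\mu_\chi=\sum_i[v(\alpha_i)/n]-\sum_j[v(\beta_j)/n],
\]
where $[t]$ is the unit mass at $t\in\RR$. By \cite[\S3.3]{De}, each $\alpha$ is an algebraic integer which is pure of weight at most $2\dim X$. So $\mu_\chi$ is supported in $[0,2\dim X]$.

A \emph{large family} is a sequence of finite sets $\Omega$ of the following kind. Each $\Omega$ is a coset of the subgroup $\{\chi:\chi^d=1\}$ in the character group of $(\FF_{q^n}^\times)^m$, where
\[
d\mid q^n-1\qquad\textrm{and}\qquad d\geq q^{\delta n}.
\]
Here $n\to\infty$ along the sequence and $\delta>0$ is fixed. Taking $d=q^n-1$ gives the family of all characters. We equip each $\Omega$ with the uniform probability measure, and \emph{convergence in probability} refers to these measures.
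\end{notation}

\begin{theorem}
\label{T:main}
There is a finite $\ZZ$-linear combination $\mu$ of point masses, depending only on $(X,f,h,\psi)$, with the following property. In every large family, and for every continuous function $\varphi$ on $\RR$,
\[
\int\varphi\,d\mu_\chi\longrightarrow\int\varphi\,d\mu\qquad\textrm{in probability.}
\]
In particular, suppose that $L(\chi,s)^{\epsilon}$ is a polynomial of degree $r$ with probability tending to $1$, for a fixed $r$ and a fixed sign $\epsilon$. Then there are real numbers $\lambda_1\leq\dots\leq\lambda_r$ such that its $i$th slope converges in probability to $\lambda_i$.
\end{theorem}

Now let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\FF_q$, and let $h_1,\dots,h_m$ be nonzero rational functions on $C$. Let $C_d$ be the smooth projective curve obtained by adjoining their $d$th roots. We assume that $C_d$ is geometrically connected for all $d$ prime to $p$. Let $\Sigma\subset C(\overline{\FF}_q)$ be the set of all zeros and poles of the $h_i$, and assume that $r=2g-2+\#\Sigma$ is positive.

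\begin{corollary}
\label{C:curves}
There are real numbers $0\leq\lambda_1\leq\dots\leq\lambda_r\leq1$, with $\lambda_i+\lambda_{r+1-i}=1$, such that the distribution of the Newton slopes of $C_d$ converges to
\[
\frac1r\big([\lambda_1]+\dots+[\lambda_r]\big)
\]
along every sequence $d\to\infty$ for which the order of $q$ modulo $d$ is $O(\log d)$. This applies for instance to $d=q^n-1$ and to $d=q^n+1$.
\end{corollary}

A similar statement holds for the L-functions of elliptic curves over $\FF_q(t^{1/d})$; see Corollary~\ref{C:elliptic}.

One might guess that the $\lambda_i$ are obtained by averaging the Hodge bound over the characters. This fails in the first case beyond the Fermat curves. Take $C=\PP^1$ and $h=(x,x-1,x-z)$, with $z\in\FF_q\setminus\{0,1\}$. Then $r=2$, and the limiting slopes are $\lambda(z)$ and $1-\lambda(z)$ for some $\lambda(z)\leq\frac12$. The averaged Hodge bound reads $\lambda(z)\geq\frac16$.

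\begin{theorem}
\label{T:four points}
For every $z\in\FF_q\setminus\{0,1\}$, we have
\[
\lambda(z)\geq\frac16+\frac1{3p^3q^3}.
\]
More precisely, for each $\varepsilon>0$, the proportion of the slopes of $C_d$ which are smaller than $\frac16+\frac1{3p^3q^3}-\varepsilon$ tends to $0$ as $d\to\infty$ through all integers prime to $p$.
\end{theorem}

The proof of Theorem~\ref{T:main} starts from the fact, familiar from \cite{AS}, that the Dwork operator of a twisted sum is a product with one factor for each digit of the exponent of $\chi$. Only finitely many operators occur as factors, so a random character gives a random product. The elementary divisors of this product bound its Newton polygon from below, and Kingman's theorem gives their growth. It remains to show that the Newton polygon nearly meets this lower bound at each vertex of the limiting polygon; convexity then settles the other abscissas. The technique of pinning a Newton polygon to a lower bound at selected abscissas appears in \cite{DWX}. Here the contact comes from an exact formula for the valuation of the trace of a cyclic product (Proposition~\ref{P:cyclic}), which is an ultrametric form of the avalanche principle of Goldstein and Schlag \cite{GS}. The formula involves only pairs of adjacent blocks of digits, and this is why small subgroups of characters can be treated. For independent invertible matrices of finite size, a law of large numbers for the spectral radius was proved by Aoun and Sert \cite{AoS}. Our operators act on an infinite-dimensional space and are not invertible, and the digits in a large family need not be independent.

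Our results leave two problems open.

\begin{question}
Does Corollary~\ref{C:curves} hold as $d\to\infty$ through all integers prime to $p$? We do not prove this. Our argument cuts the period of $1/d$ into boundedly many equidistributed blocks, and so it needs the order of $q$ modulo $d$ to be small.
\end{question}

\begin{question}
The proof gives the limiting slopes through the limits of Lemma~\ref{L:Kingman}, and not in closed form. Are they always rational? Does $\lambda(z)$ tend to $\frac16$ when the degree of $z$ over $\FF_p$ tends to infinity?
\end{question}

\section{Twisted exponential sums}

This section expresses $L(\chi,s)$ through products of finitely many completely continuous operators. The arguments are standard in Dwork's theory. We begin by passing to a torus.

\begin{lemma}
\label{L:reduction}
It is enough to prove the first assertion of Theorem~\ref{T:main} when $X=\GG_m^N$, the function $f$ is an arbitrary Laurent polynomial, and $h$ is the projection to the first $m$ coordinates.
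\end{lemma}

\begin{proof}
The measure $\mu_\chi$ is additive for partitions of $X$ into locally closed subschemes. So we may assume that $X$ is affine. We may then embed $X$ as a closed subscheme of $\GG_m^m\times\AAA^{e}$ in such a way that $h$ is the first projection. Let $g_1,\dots,g_t$ be equations for $X$, and extend $f$ to the ambient space. By orthogonality of additive characters, $q^{nkt}S(k,\chi)$ is the sum attached to the function $f+y_1g_1+\dots+y_tg_t$ on $\GG_m^m\times\AAA^{e+t}$. This change translates $\mu_\chi$ by $t$. Finally, we partition $\AAA^{e+t}$ into tori according to which coordinates vanish.
\end{proof}

Until the end of Section~\ref{S:concentration} we work in the setting of Lemma~\ref{L:reduction}, and write $f=\sum_uc_ux^u$. A hat denotes the Teichm\"uller lift, and $|u|$ is the sum of the absolute values of the coordinates of $u$.

For a suitable root $\pi$ of $\pi^{p-1}=-p$, Dwork's series $\theta(t)=\exp(\pi t-\pi t^q)=\sum_i\theta_it^i$ satisfies $v(\theta_i)\geq b_0i$ for some $b_0>0$, and
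\[
\prod_{i=0}^{k-1}\theta(\hat t^{\,q^i})=\psi(\Tr_{\FF_{q^k}/\FF_p}t)\qquad(t\in\FF_{q^k});
\]
see \cite[\S4]{Dw}. Hence the Laurent series
\[
F(x)=\prod_u\theta(\hat c_ux^u)=\sum_{u\in\ZZ^N}F_ux^u
\]
satisfies $v(F_u)\geq b|u|$ for some rational number $b>0$. Choose a finite extension $K$ of $\QQ_p$ containing $\pi$, the $\hat c_u$, and an element $\varpi$ with $v(\varpi)=b$.

\begin{definition}
Let $B$ be the $K$-Banach space with orthonormal basis $\varpi^{|u|}x^u$ for $u\in\ZZ^N$. Let $\Psi(\sum_u g_ux^u)=\sum_u g_{qu}x^u$. We regard $\calA=\{0,\dots,q-1\}^m$ as a subset of $\ZZ^N$, and for $a\in\calA$ we put
\[
U_a=\Psi\circ x^aF(x).
\]
Every character $\chi$ of $(\FF_{q^n}^\times)^m$ has the form $x\mapsto\hat x^{a}$ for a unique $a\in\{0,\dots,q^n-2\}^m$. Write $a=a_0+a_1q+\dots+a_{n-1}q^{n-1}$ with $a_i\in\calA$. We call the $a_i$ the \emph{digits} of $\chi$, and we put
\[
M_\chi=U_{a_{n-1}}\cdots U_{a_1}U_{a_0}.
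\]
\end{definition}

The entry of $U_a$ in row $u$ and column $w$ is $\varpi^{|w|-|u|}F_{qu-w-a}$, and
\begin{equation}
\label{E:rows}
v\big(\varpi^{|w|-|u|}F_{qu-w-a}\big)\geq b\big((q-1)|u|-|a|\big)\geq b(q-1)(|u|-m).
\end{equation}
So $U_a$ is completely continuous on $B$. Recall from \cite{Se} that a completely continuous operator $A$ has an entire Fredholm determinant
\[
\det(1-sA)=\sum_{k\geq0}(-1)^k\Tr(\wedge^kA)s^k=\exp\Big(-\sum_{k\geq1}\Tr(A^k)\frac{s^k}k\Big).
\]

\begin{proposition}
\label{P:trace formula}
Put $D(\chi,s)=\det(1-sM_\chi)$. Then
\[
L(\chi,s)=\prod_{j=0}^ND(\chi,q^{nj}s)^{(-1)^{N-j+1}\binom Nj}.
\]
\end{proposition}

\begin{proof}
For any series $g$ we have $g(x)\circ\Psi=\Psi\circ g(x^q)$. Therefore $M_\chi^k=\Psi^{nk}\circ G$, where
\[
G(x)=x^{a(1+q^n+\dots+q^{n(k-1)})}\prod_{i=0}^{nk-1}F(x^{q^i})=\sum_uG_ux^u.
\]
For $x\in(\FF_{q^{nk}}^\times)^N$, the value $G(\hat x)$ is the term of $S(k,\chi)$ indexed by $x$. Summing over $x$ gives
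\[
S(k,\chi)=(q^{nk}-1)^N\sum_uG_{(q^{nk}-1)u}=(q^{nk}-1)^N\,\Tr(M_\chi^k).
\]
It remains to expand $(q^{nk}-1)^N$ by the binomial theorem.
\end{proof}

\section{Concentration of Newton polygons}
\label{S:concentration}

We compare the Newton polygon of $D(\chi,s)$ with the polygon of elementary divisors of $M_\chi$. The comparison is first made for a single product of operators, and then averaged over $\chi$.

\begin{notation}
The valuation of a vector, a linear form or an operator is the least valuation of its entries in an orthonormal basis. For a completely continuous operator $A$ on $B$, put
\[
\eta_k(A)=v(\wedge^kA)\in\RR\cup\{\infty\}.
\]
This is the least valuation of a $k\times k$ minor of $A$, and $\eta_0(A)=0$. Since exterior powers respect composition,
\begin{equation}
\label{E:superadditive}
\eta_k(AA')\geq\eta_k(A)+\eta_k(A').
\end{equation}
If $k\geq1$ and $\eta_k(A)<\infty$, the \emph{gap} of $A$ at $k$ is
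\[
\gamma_k(A)=\eta_{k+1}(A)-2\eta_k(A)+\eta_{k-1}(A).
\]
We write $\NP_k(A)$ for the ordinate at $k$ of the Newton polygon of $\det(1-sA)$. It is the sum of the $k$ smallest valuations of the reciprocal zeros, and is $\infty$ if there are fewer than $k$ of them.
\end{notation}

\begin{lemma}
\label{L:elementary divisors}
Let $A$ be completely continuous.

\emph{(1)} The sequence $\eta_k(A)$ is convex in $k$, and
\[
\eta_k(A)\leq\NP_k(A)\leq v(\Tr\wedge^kA).
\]

\emph{(2)} Suppose that $k\geq1$ and $\eta_k(A)<\infty$. Then
\[
\wedge^kA=c\,(x\otimes\xi+R),
\]
where $c\in K$ has valuation $\eta_k(A)$, the vector $x$ and the linear form $\xi$ have valuation $0$, and $v(R)\geq\gamma_k(A)$.
\end{lemma}

\begin{proof}
If $A\neq0$, it has an entry of least valuation. Use this entry as a pivot to clear its row and column. These operations are isometric automorphisms of $B$, since the multipliers are integral and the entries of the pivot column tend to zero. If $A$ has rank at least $k$, then $k$ such steps give
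\[
A=P\cdot\mathrm{diag}(t_1,\dots,t_k,A')\cdot P',\qquad v(t_1)\leq\dots\leq v(t_k)\leq v(A'),
\]
with $P$ and $P'$ isometric automorphisms. Thus $\eta_j(A)=v(t_1\cdots t_j)$ for $j\leq k$, and $\eta_{k+1}(A)=\eta_k(A)+v(A')$. This proves convexity. The points $(j,v(\Tr\wedge^jA))$ lie on or above the convex polygon with ordinates $\eta_j(A)$, and so does their lower convex hull. This proves (1).

The $k$th exterior power of the middle factor has $c=t_1\cdots t_k$ as its first diagonal entry. Its other entries have valuation at least $v(c)+v(A')-v(t_k)=v(c)+\gamma_k(A)$. Applying $\wedge^kP$ and $\wedge^kP'$ gives (2).
\end{proof}

\begin{proposition}
\label{P:cyclic}
Let $k\geq1$, and let $A_1,\dots,A_J$ be completely continuous operators with $\eta_k(A_i)<\infty$. Put $A_{J+1}=A_1$ and
\[
\kappa_i=\eta_k(A_{i+1}A_i)-\eta_k(A_{i+1})-\eta_k(A_i)\geq0\qquad(1\leq i\leq J).
\]
If $\kappa_1+\dots+\kappa_J<\min_i\gamma_k(A_i)$, then
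\[
v\big(\Tr\wedge^k(A_J\cdots A_1)\big)=\sum_{i=1}^J\eta_k(A_i)+\sum_{i=1}^J\kappa_i.
\]
\end{proposition}

\begin{proof}
Put $\gamma=\min_i\gamma_k(A_i)$, and let $\equiv$ denote equality up to a term of valuation at least $\gamma$. By Lemma~\ref{L:elementary divisors}(2), we can write $\wedge^kA_i=c_iB_i$ with $v(c_i)=\eta_k(A_i)$ and $B_i\equiv x_i\otimes\xi_i$. Then
\[
B_{i+1}B_i\equiv\xi_{i+1}(x_i)\,x_{i+1}\otimes\xi_i.
\]
The left side has valuation $\kappa_i<\gamma$, and $x_{i+1}\otimes\xi_i$ has valuation $0$. Hence $v(\xi_{i+1}(x_i))=\kappa_i$. Taking the trace of a completely continuous operator does not lower its valuation, so
\[
\Tr(B_J\cdots B_1)\equiv\Tr\big((x_J\otimes\xi_J)\cdots(x_1\otimes\xi_1)\big)=\prod_{i=1}^J\xi_{i+1}(x_i).
\]
The product has valuation $\sum_i\kappa_i<\gamma$. The trace therefore has the same valuation, and we conclude by multiplying by $c_1\cdots c_J$.
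\end{proof}

We next describe the lower bound for a product with independent digits. Let $\rho_k$ be the sum of the $k$ smallest of the numbers $b(q-1)(|u|-m)$, for $u\in\ZZ^N$. Then $\rho_k/k\to\infty$. By \eqref{E:rows} and \eqref{E:superadditive}, any product $A$ of $\ell$ of the operators $U_a$ satisfies
\begin{equation}
\label{E:uniform bound}
\eta_k(A)\geq\ell\rho_k.
\end{equation}

\begin{lemma}
\label{L:Kingman}
Let $a_0,a_1,\dots$ be independent and uniformly distributed in $\calA$. There are constants $\Lambda_k\in\RR\cup\{\infty\}$ such that, almost surely,
\[
\lim_{\ell\to\infty}\frac1\ell\,\eta_k(U_{a_{\ell-1}}\cdots U_{a_0})=\Lambda_k\qquad(k\geq0).
\]
The sequence $\Lambda_k$ is convex, $\Lambda_0=0$, and $\Lambda_k/k\to\infty$.
\end{lemma}

\begin{proof}
Suppose first that $\eta_k$ is infinite on the product attached to some finite word. Almost surely this word occurs in the sequence $(a_i)$. Then \eqref{E:superadditive} and \eqref{E:uniform bound} show that the limit is $\infty$.

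Otherwise, the values of $-\eta_k$ on products of consecutive factors form a stationary subadditive process of integrable random variables over a Bernoulli shift. Kingman's theorem \cite{Ki} states that such a process, divided by the length, converges almost surely to a constant in $[-\infty,\infty)$. The last assertions follow from Lemma~\ref{L:elementary divisors}(1) and \eqref{E:uniform bound}.
\end{proof}

Define the \emph{Lyapunov exponents} by $\sigma_k=\Lambda_k-\Lambda_{k-1}$ if $\Lambda_k<\infty$, and $\sigma_k=\infty$ otherwise. They form a nondecreasing sequence tending to infinity. The next lemma allows us to apply Lemma~\ref{L:Kingman} to short stretches of the digits of a character. From now on, digits are indexed modulo $n$.

\begin{lemma}
\label{L:digits}
Let $d\mid q^n-1$, and let $\chi$ be uniformly distributed in a coset of $\{\chi:\chi^d=1\}$. If $q^\ell\leq d$, then for every $i$ the word $(a_i,\dots,a_{i+\ell-1})$ takes each value in $\calA^\ell$ with probability at most $2^m/\#\calA^\ell$.
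\end{lemma}

\begin{proof}
The point $\alpha=a/(q^n-1)\in[0,1)^m$ has the periodic base $q$ expansion $0.a_{n-1}\cdots a_0a_{n-1}\cdots$. Choose $j\geq0$ with $j\equiv-i-\ell\pmod n$. Prescribing the word amounts to placing $q^j\alpha$ modulo $\ZZ^m$ in a half-open cube of side $q^{-\ell}$. Since $q$ is prime to $d$, this point is uniformly distributed in a coset of $(\frac1d\ZZ/\ZZ)^m$. So the probability is at most $(q^{-\ell}+d^{-1})^m\leq2^mq^{-m\ell}$.
\end{proof}

Let $s_1(\chi)\leq s_2(\chi)\leq\cdots$ be the slopes of the Newton polygon of $D(\chi,s)$, divided by $n$. If $D(\chi,s)$ is a polynomial, we complete the list with $\infty$.

\begin{theorem}
\label{T:Fredholm}
In every large family and for every $k\geq1$, the slope $s_k(\chi)$ converges in probability to $\sigma_k$.
\end{theorem}

\begin{proof}
All limits in this proof are in probability. Fix an integer $J\geq4/\delta$. Cut $a_0,\dots,a_{n-1}$ into $J$ consecutive blocks, each of length $n/J+O(1)$, and let $A_1,\dots,A_J$ be the corresponding products. Then $M_\chi=A_J\cdots A_1$. Put $A_{J+1}=A_1$.

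For large $n$, each of $A_i$ and $A_{i+1}A_i$ is attached to at most $\delta n$ cyclically consecutive digits. By Lemma~\ref{L:digits}, an event concerning these digits has at most $2^m$ times the probability that it would have for independent digits. Lemma~\ref{L:Kingman} therefore gives, for every $k$ and $i$,
\begin{equation}
\label{E:blocks}
\frac{\eta_k(A_i)}n\longrightarrow\frac{\Lambda_k}J,\qquad\frac{\eta_k(A_{i+1}A_i)}n\longrightarrow\frac{2\Lambda_k}J.
\end{equation}

We claim that $\NP_k(M_\chi)/n\to\Lambda_k$ for all $k$. By Lemma~\ref{L:elementary divisors}(1) and \eqref{E:superadditive},
\begin{equation}
\label{E:lower bound}
\frac{\NP_k(M_\chi)}n\geq\frac1n\sum_{i=1}^J\eta_k(A_i)\longrightarrow\Lambda_k.
\end{equation}
This proves the claim when $\Lambda_k=\infty$.

Call $k$ a \emph{vertex} if $k=0$, or if $\Lambda_k<\infty$ and $\sigma_k<\sigma_{k+1}$. Let $k\geq1$ be a vertex. By \eqref{E:blocks}, the numbers $\eta_k(A_i)$ are finite with probability tending to $1$, and
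\[
\frac{\kappa_i}n\longrightarrow0,\qquad\frac{\gamma_k(A_i)}n\longrightarrow\frac{\sigma_{k+1}-\sigma_k}J\in(0,\infty].
\]
As $J$ is fixed, Proposition~\ref{P:cyclic} applies with probability tending to $1$. When it applies, it yields
\[
\frac{\NP_k(M_\chi)}n\leq\frac{v(\Tr\wedge^kM_\chi)}n=\frac1n\sum_{i=1}^J\big(\eta_k(A_i)+\kappa_i\big)\longrightarrow\Lambda_k.
\]
With \eqref{E:lower bound}, this proves the claim at all vertices.

Since $\sigma_j\to\infty$, any other $k$ with $\Lambda_k<\infty$ lies between two consecutive vertices. The sequence $\Lambda_j$ is linear between these vertices, while $\NP_j(M_\chi)$ is convex. So the upper bounds at the two vertices give the required upper bound at $k$, and the claim follows from \eqref{E:lower bound}.

If $\Lambda_k<\infty$, the theorem follows by taking differences. If $\Lambda_k=\infty$, it follows from the inequality $s_k(\chi)\geq\NP_k(M_\chi)/kn$.
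\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:reduction}, we may work on a torus. Let $\varphi$ be continuous with compact support, and put $\varphi(\infty)=0$. Proposition~\ref{P:trace formula} gives
\[
\int\varphi\,d\mu_\chi=\sum_{j=0}^N(-1)^{N-j+1}\binom Nj\sum_{k\geq1}\varphi\big(s_k(\chi)+j\big).
\]
By \eqref{E:uniform bound} and Lemma~\ref{L:elementary divisors}(1), we have $s_k(\chi)\geq\rho_k/k$. So the inner sum may be truncated at an index independent of $\chi$ and $n$. By Theorem~\ref{T:Fredholm}, the integral converges in probability to $\int\varphi\,d\mu$, where
\[
\mu=\sum_{j=0}^N(-1)^{N-j+1}\binom Nj\sum_{k:\,\sigma_k<\infty}[\sigma_k+j].
\]
This is a locally finite $\ZZ$-linear combination of point masses, and it does not depend on the family. All the $\mu_\chi$ are supported in $[0,2N]$, hence so is $\mu$. Thus $\mu$ is a finite combination, and the condition on the support of $\varphi$ can be dropped.

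We turn to the second assertion, for general $X$. The measure $\epsilon\mu_\chi$ is positive of mass $r$ with probability tending to $1$. So $\epsilon\mu$ is positive of mass $r$. Its coefficients are integers, so $\epsilon\mu=[\lambda_1]+\dots+[\lambda_r]$ with $\lambda_1\leq\dots\leq\lambda_r$. Taking $\varphi(t)=t^j$ for $1\leq j\leq r$, we see that the first $r$ power sums of the slopes converge to those of the $\lambda_i$. The ordered slopes depend continuously on these power sums, and the theorem follows.
\end{proof}

\section{Kummer towers of curves}

We first derive the limit laws for curves and for elliptic curves. We then study the tower with four branch points by means of the Cartier operator.

\begin{proof}[Proof of Corollary~\ref{C:curves}]
Take $X=C\setminus\Sigma$ and $f=0$, and let $n$ be the order of $q$ modulo $d$. The hypothesis on $d$ says that the groups $\{\chi:\chi^d=1\}$ form a large family. A nontrivial $\chi$ in this group defines a tame local system of rank one on $X$, which is geometrically nontrivial because $C_d$ is geometrically connected. By the Grothendieck--Ogg--Shafarevich formula, $L(\chi,s)$ is a polynomial of degree $r$. By Theorem~\ref{T:main}, its slopes converge in probability to numbers $\lambda_1,\dots,\lambda_r$.

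The inertia group of $C_d\to C$ at a point $P\in\Sigma$ has order $d/\gcd(d,\mathrm{ord}_Ph_1,\dots,\mathrm{ord}_Ph_m)$. So $C_d\setminus X_d$ has $O(d^{m-1})$ geometric points. Up to $O(d^{m-1})$ exceptions, the slopes of $C_d$ are therefore the $r(d^m-1)$ slopes of the polynomials $L(\chi,s)$ with $\chi\neq1$. This gives the limit law. The slopes of $C_d$ lie in $[0,1]$ and are symmetric under $t\mapsto1-t$, so the same is true of the $\lambda_i$.
\end{proof}

\begin{corollary}
\label{C:elliptic}
Let $E$ be a non-isotrivial elliptic curve over $\FF_q(t)$, and let $E_d$ be its base change to $\FF_q(t^{1/d})$. There are finitely many real numbers $\lambda_1,\dots,\lambda_r$ such that, for $d\to\infty$ as in Corollary~\ref{C:curves} and for every continuous $\varphi$,
\[
\frac1d\sum_{\lambda}\varphi(\lambda)\longrightarrow\sum_{i=1}^r\varphi(\lambda_i),
\]
where $\lambda$ runs over the slopes of the Hasse--Weil L-function of $E_d$.
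\end{corollary}

\begin{proof}
Let $X$ be an affine minimal Weierstrass model of $E$ over $\FF_q[t,t^{-1}]$, with $h=t$ and $f=0$. The fiber over $t\in\FF_{q^{nk}}^\times$ has $q^{nk}-a_t$ points, where $a_t$ is the local trace of Frobenius. So for $\chi\neq1$, the function $L(\chi,s)^{-1}$ is the L-function of $E$ twisted by $\chi$, without its Euler factors at $0$ and $\infty$. Since $E$ is not isotrivial, its rational Tate module is geometrically irreducible. Since the twist is tame, it follows that these twisted L-functions are polynomials of a degree $r$ independent of $\chi$. Their product over all $\chi$ with $\chi^d=1$ is the L-function of $E_d$ over $\FF_{q^n}(t^{1/d})$, without its Euler factors at $0$ and $\infty$. These two factors and the trivial character account for boundedly many slopes. Now apply Theorem~\ref{T:main}.
\end{proof}

\begin{remark}
For $\varphi(\lambda)=\max(1-\lambda,0)$, the sum in Corollary~\ref{C:elliptic} is the term involving slopes in Ulmer's formula for the dimension of the Tate--Shafarevich group \cite[\S4]{Ul}. Its asymptotic behavior is determined in \cite{Ul} for elliptic curves related to Fermat surfaces, and there no restriction on the order of $q$ modulo $d$ is needed.
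\end{remark}

\begin{notation}
For the rest of the paper, $C=\PP^1$ and $h=(x,x-1,x-z)$, and we work over $\overline{\FF}_p$. Let $H$ be the first crystalline cohomology group of $C_d$ and $V$ its Verschiebung. By symmetry, the slopes of $V$ are the Newton slopes of $C_d$. We use the following facts from \cite{Od}: the image of $V$ on $H/pH=H^1_{\mathrm{dR}}(C_d)$ is $H^0(C_d,\Omega^1)$, and on this subspace $V$ is the Cartier operator $\calC$.

We represent elements $\alpha$ of $(\frac1d\ZZ/\ZZ)^3$ by points of $[0,1)^3$, and put
\[
|\alpha|=\alpha_1+\alpha_2+\alpha_3,\qquad e_\alpha=x^{-\alpha_1}(x-1)^{-\alpha_2}(x-z)^{-\alpha_3}.
\]
Let $H_\alpha$ be the summand of $H$ on which the Galois group acts through the Teichm\"uller lift of its character on $e_\alpha$. Then $V$ maps $H_{p\alpha}$ into $H_\alpha$. Each $H_\alpha$ has rank at most $2$.

Call $\alpha$ \emph{regular} if none of $\alpha_1,\alpha_2,\alpha_3,|\alpha|$ is an integer. This excludes $O(d^2)$ elements, and regularity is preserved under multiplication by $p$. For regular $\alpha$, a computation of orders above $0,1,z,\infty$ shows that the holomorphic differentials in $H_\alpha/pH_\alpha$ are the forms $P(x)e_\alpha\,dx$, where $P$ is a polynomial with $\deg P<|\alpha|-1$. They form a space of dimension $\lfloor|\alpha|\rfloor$, and $H_\alpha$ has rank $2$.
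\end{notation}

Fix a regular $\alpha$, and let $(\alpha^{(i)})_{i\in\ZZ}$ be the periodic sequence with $\alpha^{(0)}=\alpha$ and $p\alpha^{(i)}=\alpha^{(i-1)}$ in $(\frac1d\ZZ/\ZZ)^3$. Write $V_i$ for the map $V:H_{\alpha^{(i-1)}}\to H_{\alpha^{(i)}}$. If $|\alpha^{(i)}|<1$, then $V_i$ is divisible by $p$. The region $|\alpha|<1$ has volume $\frac16$, and this is the origin of the Hodge bound. The next lemma gives a second source of divisibility. Write $q=p^e$, and put
\[
Q=pq,\qquad A=(Q-q+1,\ q-1,\ q-1),\qquad\calR=\Big\{\frac{\beta+A}Q:\ \beta\in(0,1)^3,\ 1<|\beta|<2\Big\}.
\]
The set $\calR$ is contained in $(0,1)^3$ and has volume $\frac23Q^{-3}$.

\begin{lemma}
\label{L:string}
Suppose that $\alpha^{(i+e+1)}\in\calR$.

\emph{(1)} The numbers $|\alpha^{(i)}|$ and $|\alpha^{(i+e+1)}|$ lie in $(1,2)$, and $|\alpha^{(i+j)}|>2$ for $1\leq j\leq e$.

\emph{(2)} The composite $V_{i+e+1}\cdots V_{i+1}V_i$ is divisible by $p$.
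\end{lemma}

\begin{proof}
Write $\beta'=\alpha^{(i+e+1)}=(\beta+A)/Q$ as in the definition of $\calR$. Then $\alpha^{(i)}=\beta$, and $|\beta'|=(|\beta|+Q+q-1)/Q$ lies in $(1,2)$. For $1\leq j\leq e$, reducing $A$ modulo $p^j$ gives
\[
\alpha^{(i+j)}=p^{-j}\big(\beta+(1,p^j-1,p^j-1)\big),\qquad|\alpha^{(i+j)}|=2+p^{-j}(|\beta|-1)>2.
\]
This proves (1).

The image of $V_i$ modulo $p$ is spanned by $e_\beta\,dx$. We have $e_\beta=e_{\beta'}^Q\,G(x)$, where
\[
G(x)=x^{Q-q+1}(x-1)^{q-1}(x-z)^{q-1}.
\]
Since $\deg G<2Q-1$, it follows that $\calC^{e+1}(e_\beta\,dx)=c^{1/Q}e_{\beta'}\,dx$, where $c$ is the coefficient of $x^{Q-1}$ in $G$. In characteristic $p$ we have $(x-y)^{q-1}=\sum_{j=0}^{q-1}y^{q-1-j}x^j$. So $c$, which is the coefficient of $x^{q-2}$ in $(x-1)^{q-1}(x-z)^{q-1}$, is given by
\[
c=z+z^2+\dots+z^{q-1}=\frac{z^q-z}{z-1}=0.
\]
This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:four points}]
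Let $\phi$ be the function on $[0,1)^3$ which equals $1$ where $|\alpha|<1$, equals $\frac12$ on $\calR$, and vanishes elsewhere. Its integral is
\[
I=\frac16+\frac1{3Q^3}.
\]
Let $\bar\phi(\alpha)$ be the mean of $\phi$ over the orbit of $\alpha$ under multiplication by $p$.

Let $\alpha$ be regular. Consider the strings of indices $i,\dots,i+e+1$ with $\alpha^{(i+e+1)}\in\calR$. By Lemma~\ref{L:string}(1), two distinct strings can meet only at an end, and no string contains an index $j$ with $|\alpha^{(j)}|<1$. Keeping every second string, we obtain disjoint strings. By Lemma~\ref{L:string}(2), the composite $V_\ell\cdots V_1$ is then divisible by $p$ to the power $\ell\bar\phi(\alpha)-O(1)$, with an implied constant independent of $\ell$. Letting $\ell\to\infty$, we find that all slopes of $V$ on the sum of the $H_\beta$, for $\beta$ in the orbit of $\alpha$, are at least $\bar\phi(\alpha)$.

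It remains to show that $\bar\phi(\alpha)$ is close to $I$ for most $\alpha$. Put $\phi_\ell(\alpha)=\frac1\ell\sum_{j<\ell}\phi(p^j\alpha)$, a Riemann integrable function on $(\RR/\ZZ)^3$. It has the same orbit means as $\phi$. Hence
\[
\limsup_{d\to\infty}\frac1{d^3}\sum_\alpha\big|\bar\phi(\alpha)-I\big|\leq\lim_{d\to\infty}\frac1{d^3}\sum_\alpha\big|\phi_\ell(\alpha)-I\big|=\int_{(\RR/\ZZ)^3}|\phi_\ell-I|.
\]
Multiplication by $p$ is ergodic on $(\RR/\ZZ)^3$, so the right side tends to $0$ as $\ell\to\infty$. This proves the second assertion of the theorem. The first follows from it and Corollary~\ref{C:curves}.
\end{proof}

\begin{example}
The limit in Corollary~\ref{C:curves} can depend on the position of the branch points. Consider the quotient tower
\[
y^d=\frac{x(x-1)}{x-z},
\]
for which $r=2$. Its cohomology is the sum of the $H_\alpha$ with $\alpha=(t,t,1-t)$ and $0<t<1$. Each of these contains a single line of holomorphic differentials modulo $p$. If $a/p<t<(a+1)/p$, the Cartier operator into this line vanishes exactly when $P_a(z)=0$, where $P_a(z)$ is the coefficient of $x^{p-1}$ in $x^a(x-1)^a(x-z)^{p-1-a}$. The polynomial $P_a$ is nonzero, since $P_a(0)=(-1)^a$.

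If $z$ is not a root of any of $P_0,\dots,P_{p-1}$, then every curve in this tower is ordinary, and $\lambda_1=0$. If some $P_a(z)$ vanishes, then $V_iV_{i-1}$ is divisible by $p$ whenever the first coordinate of $\alpha^{(i)}$ lies in $(a/p,(a+1)/p)$. The argument just given then shows that $\lambda_1\geq1/(2p)$. For odd $p$, the polynomial $P_{(p-1)/2}$ is the Hasse invariant of the Legendre curve, so the second case occurs for every supersingular $z$.
\end{example}

\end{document}
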